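\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\dens}{\mathrm{dens}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\HC}{\textsf{HC}}
\newcommand{\Dense}{\textsf{Dense}}
\newcommand{\YES}{\textsf{YES}}
\newcommand{\NO}{\textsf{NO}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\bN}{\bar N}

\title{Hierarchical Clustering:\\ Super-Constant Hardness, Even for Well-Clustered Graphs}
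\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dasgupta's cost for hierarchical clustering can be approximated within $O(\sqrt{\log n})$ in polynomial time, while the known hardness results exclude only constant factors. We prove a lower bound that grows with the input: no polynomial-time algorithm has ratio $o\big(\sqrt{\log\log n/\log\log\log n}\big)$, unless \textsf{SAT} has randomised algorithms of time $2^{s^{\eps}}$ on formulas of size $s$, for every $\eps>0$. The same bound holds for uniform sparsest cut, minimum bisection and minimum linear arrangement in weighted graphs. Our hard instances have $k$ clusters, with $\lambda_k\le k^{-13}$ and $\lambda_{k+1}\ge 1/2$. Hence the $O(1)$-approximation of Manghiuc and Sun for well-clustered graphs cannot be made independent of $k$. We also answer their question about \texttt{Average Linkage} by showing that its ratio can be $\Omega(\sqrt n)$ on an expander.
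\end{abstract}

\tableofcontents

\section{Introduction}

A hierarchical clustering (\HC) arranges the vertices of a similarity graph as the leaves of a binary tree. Dasgupta~\cite{Das16} proposed to charge every edge its weight times the size of the smallest cluster containing both endpoints. How well this cost can be approximated has been a central question ever since. The best polynomial-time ratio is $O(\sqrt{\log n})$~\cite{CC17,CKMM19}. Constant ratios are known for structured inputs, notably for graphs with a bounded number of well-defined clusters~\cite{MS21}. On the negative side, every fixed constant is known to be hard. To our knowledge, no explicit growing factor has been proved hard under a standard assumption, either for Dasgupta's cost or for the uniform sparsest cut problem that underlies it.

\subsection{Our contribution}

Our main result gives such a factor.

\begin{theorem}[informal statement of Theorem~\ref{thm:main}]
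Unless \textsf{NP} has randomised subexponential-time algorithms, Dasgupta's cost cannot be approximated in polynomial time within $o\big(\sqrt{\log\log n/\log\log\log n}\big)$. This holds even for well-clustered graphs with $k=n^{\Omega(1)}$ clusters.
\end{theorem}

Manghiuc and Sun~\cite{MS21} obtain the ratio $O(k^{22}/\lambda_{k+1}^{10})$ when $\lambda_k$ is at most a small constant times $k^{-12}$. Our instances meet this condition and have $\lambda_{k+1}\geq1/2$, so the ratio must grow with $k$. The same lower bound follows for uniform sparsest cut, minimum bisection and minimum linear arrangement (Corollary~\ref{cor:others}).

The only hardness result we need is Khot's quasi-random PCP~\cite{Kho06}. Our work lies in amplifying its constant gap.

\begin{theorem}[informal statement of Theorem~\ref{thm:cut}]
Any constant gap for finding dense sub-hypergraphs, on inputs of size $m$, can be turned into a gap of $\Omega(\sqrt L)$ for balanced cuts in time $m^{L^{O(L)}}$.
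\end{theorem}

The vertices of the new graph are real-valued functions of an unknown solution, and the intended cut compares the value of each function with a threshold. A typical vertex is a sum of $L$ stages of rare events, and every stage contributes equally to the variance. We show that a cut which does not come from a solution must pay for each stage it uses: one derivative of the cut, in a direction that stays bounded on true solutions, increases at every such stage. That direction depends on the cut. We therefore need edges that charge for the \emph{largest} of many derivatives and not for their sum. Our Seminorm Lemma (Lemma~\ref{lem:norm}) provides such edges for an arbitrary seminorm of the gradient, and may be useful elsewhere.

Finally, Manghiuc and Sun ask whether \texttt{Average Linkage} is an $O(1)$-approximation for well-clustered graphs. A short example shows that it is not, even for one cluster (Theorem~\ref{thm:AL}).

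\subsection{Related work}

The first approximation algorithms for Dasgupta's cost appear in~\cite{Das16,RP17}. Charikar and Chatziafratis~\cite{CC17} and Cohen-Addad et al.~\cite{CKMM19} showed that recursive use of an $\alpha$-approximation for uniform sparsest cut gives an $O(\alpha)$-approximate tree. With~\cite{ARV09}, this yields $O(\sqrt{\log n})$. Better guarantees hold for stochastic block models~\cite{CKM17} and for well-clustered graphs~\cite{MS21,LMS23}. Kapralov et al.~\cite{KKLMW} estimate the optimum of bounded-degree graphs with $k$ clusters within $O(\sqrt{\log k})$.

Hardness of every constant factor was first derived from the Small Set Expansion Hypothesis~\cite{RP17,CC17}, through~\cite{RST12}. Under the assumption that we use, Khot~\cite{Kho06} and Amb\"uhl et al.~\cite{AMS11} ruled out approximation schemes for minimum bisection, uniform sparsest cut and minimum linear arrangement. Growing factors under a quantitative Unique Games Conjecture are known for sparsest cut with general demands~\cite{CKKRS06}, but hardness for general demands is not known to transfer to uniform demands.

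The closest work is a recent manuscript of OpenAI~\cite{OAI26}, which proves that uniform sparsest cut is \textsf{NP}-hard to approximate within every fixed constant. It fixes the factor first and claims no uniform bound on the size of the reduction. Bonnet~\cite{Bon26} extended the result to width parameters, bisection and linear arrangement, and his Lemma~4 also implies it for Dasgupta's cost. Rashkovits~\cite{Ras26} derived a constant gap for densest $k$-subgraph from it.

We owe our general plan to the proof outline in~\cite{OAI26}. That outline uses real-valued \emph{scores} as vertices, sums rare predicates at several scales, follows the cut along smoothed paths, and extracts a response that respects inclusions. We implement this plan with our own construction and analysis, whose size can be controlled. Our first conclusion uses no statement from~\cite{OAI26}. The Cartesian powers and pendant vertices in Section~\ref{sec:hc} follow~\cite{Bon26}. Lemma~\ref{lem:rare} combines the usual product amplification with a fingerprint argument in the style of~\cite{KW82}. Repeatedly increasing a directional derivative is a familiar idea in the study of Lipschitz functions~\cite{Pre90}.

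\subsection{Organisation}

Section~\ref{sec:pre} fixes notation and states the problem we reduce from. Section~\ref{sec:cut} proves the gap for balanced cuts. Section~\ref{sec:hc} applies it to hierarchical clustering and gives the example for \texttt{Average Linkage}. Section~\ref{sec:conc} lists open problems.

\section{Preliminaries}\label{sec:pre}

A graph $G=(V,E,w)$ is undirected, has $n$ vertices, and has nonnegative rational weights. We write $\cut_G(S)$ for the weight of the edges with exactly one endpoint in $S$, and $\mathrm{vol}(S)$ for the sum of the weighted degrees in $S$. The conductance of $G$ is the minimum of $\cut_G(S)/\mathrm{vol}(S)$ over nonempty $S$ with at most half of the volume. The eigenvalues of the normalised Laplacian are $\lambda_1\le\dots\le\lambda_n$. For disjoint nonempty sets $S_1,\dots,S_k$, the easy direction of the higher-order Cheeger inequality~\cite{LOT14} gives
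\begin{equation}\label{eq:cheeger}
\lambda_k\le 2\max_i \cut_G(S_i)/\mathrm{vol}(S_i).
\end{equation}
We write $x_+=\max\{x,0\}$, and $\TV$ for total variation distance. A binomial variable $X$ of mean at most $\mu$ has $\E\,2^X\le e^\mu\le4^\mu$, and so
\begin{equation}\label{eq:bin}
\Pr[X>2\mu+L^2]\le 2^{-L^2}.
\end{equation}

\subsection{Hierarchical clustering}

An \HC\ tree $\T$ of $G$ is a rooted binary tree with leaf set $V$. We identify a node with the set of leaves below it, and write $x\vee y$ for the lowest common ancestor of $x$ and $y$. Dasgupta's cost is
\[
\cost_G(\T)\triangleq\sum_{\{x,y\}\in E}w_{xy}\,|x\vee y|,
\]
and $\OPT_G$ is its minimum. Walking from the root to the larger child, we reach a node of size between $n/3$ and $2n/3$. Every edge leaving that node is charged at least $n/3$ times its weight. Hence
\begin{equation}\label{eq:balanced}
\OPT_G\ge \frac n3\,\min\{\cut_G(S): n/3\le|S|\le 2n/3\}.
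\end{equation}

\subsection{Dense sub-hypergraphs}

Consider a list of $m$ tuples of length $r$ over a ground set. Let $\nu$ be the distribution of a uniformly random entry of a uniformly random tuple. Let $\dens(X)$ be the fraction of tuples whose entries all lie in $X$.

\begin{definition}
A \Dense\ problem is given by an integer $r$ and rational constants $0<p_1<p_0\le q_0<q_1<1$. A list is a \YES\ instance if some $X$ has $\nu(X)\le q_0$ and $\dens(X)\ge p_0$. It is a \NO\ instance if every $X$ with $\nu(X)\le q_1$ has $\dens(X)\le p_1$.
\end{definition}

\begin{lemma}[Quasi-random PCP, \cite{Kho06}; see also \cite{AMS11}]\label{lem:khot}
For every $\eps>0$ there are an integer $r$ and a randomised reduction of time $2^{O(s^\eps)}$ from \textsf{SAT} formulas of size $s$ to lists of $r$-tuples with uniform $\nu$, with the following properties. If the formula is satisfiable, some $X$ with $\nu(X)=1/2$ has $\dens(X)\ge(1-O(1/r))2^{-(r-1)}\ge\frac32\,2^{-r}$. Otherwise, every $X$ with $\nu(X)=1/2$ has $\dens(X)\le2^{-r}+2^{-20r}$.
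\end{lemma}

Adding a set of measure $\delta$ to $X$ raises $\dens(X)$ by at most $r\delta$. Taking $\delta=2^{-r}/(10r)$ shows that Lemma~\ref{lem:khot} is a reduction to a \Dense\ problem. The next statement rests on recent preprints, and we use it only for the second conclusion of Theorem~\ref{thm:main}.

\begin{lemma}[Lemma~3 of \cite{Bon26}, based on \cite{OAI26}]\label{lem:oai}
Let $\eta_0=1/40000$. For every fixed integer $h\ge1$, there is a polynomial-time reduction from \textsf{3SAT} to graphs of total weight at most a constant $W\ge1$, with the following properties. If the formula is satisfiable, some cut of weight at most $1$ has at least $\eta_0n$ vertices on each side. Otherwise, $\cut(X)\ge h|X|(n-|X|)/n^2$ for every $X$.
\end{lemma}

This lemma also leads to \Dense\ problems (compare~\cite{Ras26}). Put $h=48/\eta_0$, $\delta=\eta_0/10$ and $\kappa=\delta/(2W)$. Draw each edge $e$ with probability $\delta w_e/W$. With the remaining probability draw $(x,x)$ for a uniform vertex $x$. Then
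\[
\dens(X)=\nu(X)-\kappa\,\cut(X),\qquad \big|\nu(X)-|X|/n\big|\le\delta.
\]
Let $q$ range over the multiples of $\kappa$ in $[0.9\eta_0,0.6]$. In the satisfiable case, some $q$ and $X$ have $\nu(X)\le q$ and $\dens(X)\ge q-2\kappa$. In the other case, suppose $\nu(X)\le q+\kappa$. Either $\nu(X)\le q-5\kappa$, or $|X|/n\in[\eta_0/2,3/4]$ and $\cut(X)\ge6$. Both give $\dens(X)\le q-5\kappa$. A list of polynomial length approximates the distribution within $\kappa/10$, which keeps both gaps. So \textsf{3SAT} reduces in polynomial time to a disjunction of constantly many \Dense\ problems.

\section{Hardness of balanced cuts}\label{sec:cut}

Throughout this section we fix a \Dense\ problem. The constants hidden in $O(\cdot)$ may depend on it, and $m$ and the integer $L$ are sufficiently large. We prove the following.

\begin{theorem}\label{thm:cut}
There are a constant $c\in(0,1]$ and a deterministic algorithm that, given $L$ and an instance with $m$ tuples, runs in time $m^{L^{O(L)}}$ and outputs a graph $G_0$ and a probability measure $\pi$ on its vertices such that:
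\begin{enumerate}
\item for a \YES\ instance, some $S$ has $\pi(S)\in[1/3,2/3]$ and $\cut_{G_0}(S)\le1$;
\item for a \NO\ instance, every $S$ has $\cut_{G_0}(S)\ge c\sqrt L\,\pi(S)(1-\pi(S))-1$.
\end{enumerate}
The weights and masses have a common denominator, and this denominator and all numerators are at most $m^{L^{O(L)}}$.
\end{theorem}

Section~\ref{sec:tools} states two tools and Section~\ref{sec:red} gives the reduction. Sections~\ref{sec:yes} and~\ref{sec:no} analyse it. The proof of the Seminorm Lemma is deferred to Section~\ref{sec:norm}.

\subsection{Rare events and seminorms}\label{sec:tools}

We first turn the instance into pairs of Boolean variables $z(u)$, $z(v)$. In a solution, both are rarely true and the first implies the second. We call an assignment $z$ \emph{consistent} if $z(u)\le z(v)$ for every pair $(u,v)$ of positive probability.

\begin{lemma}\label{lem:rare}
There are rationals $p,q,\chi\ge L^{-O(1)}$ with $p\le q\le1/(2L)$ and $\chi\le1$, and a distribution on pairs $(u,v)$ computable in time $m^{O(\log L)}$, such that:
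\begin{enumerate}
\item for a \YES\ instance, some consistent $z$ has $p\le\E\,z(u)\le2p$ and $\E\,z(v)\le q$;
\item for a \NO\ instance and any set $T$ with $\Pr[v\in T]\le2Lq$, we have $\Pr[v\notin T\mid u]\ge\chi$ for all $u$ outside a set of probability at most $p/L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a constant integer $A$ with $(eA/p_1)(p_1/p_0)^A\le1/2$. Choose $\ell'=O(\log L)$ with $2^{\ell'}\ge L$ and $(q_1/q_0)^{\ell'}>2L$. Set $\ell=A\ell'$, $p=p_0^\ell$, $q=q_0^{\ell'}$ and $\chi=(2r)^{-\ell}$. Let $u$ be a sequence of $\ell$ independent uniform members of the list. Choose $\ell'$ of its positions uniformly, and take a uniform entry from the tuple at each. Let $v$ be the sequence of these entries in order, so that $v\sim\nu^{\ell'}$. The variables named by $u$'s and by $v$'s are regarded as distinct.

For a \YES\ instance with set $X$, let $z(v)=1$ if all entries of $v$ lie in $X$. The sequences $u$ lying entirely in $X$ have probability at least $p$, and each has probability $m^{-\ell}\le p$. Set $z(u)=1$ on a subset of them with probability in $[p,2p]$.

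For a \NO\ instance, let $\phi(\tau)$ be the probability that a prefix $\tau$, completed by independent samples from $\nu$, lies in $T$. By Markov's inequality, the set $C(\tau)=\{x:\phi(\tau,x)>\phi(\tau)/q_1\}$ has measure at most $q_1$. Start with the empty $\tau$ and read the tuples of $u$ in order. While $|\tau|<\ell'$, append to $\tau$ the first entry of the current tuple outside $C(\tau)$. If there is no such entry, we say that the step fails. Given the past, a step fails with probability at most $p_1$. So $\tau$ remains shorter than $\ell'$ with probability at most
\[
\binom{\ell}{\ell'}p_1^{\ell-\ell'}\le(eA/p_1)^{\ell'}p_1^\ell\le2^{-\ell'}p\le p/L.
\]
If $\tau$ reaches length $\ell'$, then $\phi(\tau)\le2Lq/q_1^{\ell'}<1$, which means $\tau\notin T$. Given $u$, we have $v=\tau$ with probability at least $\chi$.
\end{proof}

\begin{definition}[Scores]
A \emph{score} is a rational-valued function of the assignment $z$. For a finite set $\mathcal E$ of weighted edges between scores, a function $F$ on scores and an assignment $z$, let
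\[
\cut_{\mathcal E}(F)\triangleq\sum_{e=\{f,f'\}\in\mathcal E}w_e|F(f)-F(f')|,\qquad
\len_{\mathcal E}(z)\triangleq\sum_{e=\{f,f'\}\in\mathcal E}w_e|f(z)-f'(z)|.
\]
For a random score $X$ and a score $g$, let $\partial(X,g)\triangleq\E[F(X+g)-F(X)]$.
\end{definition}

We store a score as its unique multilinear polynomial, so equal functions give the same vertex. Random scores always have finite support and rational probabilities. A random edge \emph{of weight $w$} stands for all its outcomes, each with weight $w$ times its probability.

\begin{lemma}[Seminorm Lemma]\label{lem:norm}
Let $R\ge2$ and $j\ge1$ be integers, and let $B\ge1$ and $\eta>0$. Let $g_1,\dots,g_D$ be scores with values in $\eta\mathbb Z$ that together depend on at most $j$ variables. Let $X$ be a random score with $\TV(X,X+g_i)\le R^{-j-2}$ for all $i$. Let $\|\cdot\|$ be a seminorm on $\mathbb R^D$, and let $e_1,\dots,e_D$ be the standard basis. Then there is an edge set $\mathcal E$ such that:
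\begin{enumerate}
\item $\|(\partial(X,g_i))_i\|\le\cut_{\mathcal E}(F)$ for every $F$;
\item $\len_{\mathcal E}(z)\le\|(g_i(z))_i\|+\frac{8jDB^2\eta}{R}\sum_i\|e_i\|$ whenever $|g_i(z)|\le B\eta$ for all $i$.
\end{enumerate}
The set $\mathcal E$ is explicit, and has at most $R^{\mathrm{poly}(j,D)}$ edges per outcome of $X$.
\end{lemma}

\subsection{The reduction}\label{sec:red}

With $p,q,\chi$ from Lemma~\ref{lem:rare}, put
\[
J=\left\lceil\frac{L^5}{p\chi}\right\rceil,\qquad \eps=J^{-4},\qquad D_s=J^{6s+6},\qquad h_s=D_s^{-1/2}\quad(0\le s\le L),\qquad D=\sum_{s=1}^LD_s.
\]
Then $D=L^{O(L)}$, so $2^{-L^2}$ is smaller than any fixed power of $1/D$. For smoothing we use
\[
B=D^2,\qquad R=D^9,\qquad R_*=BR^{2D+2},\qquad Q=D^{10}R_*,\qquad\eta=h_L/Q.
\]

\paragraph{Step 1: Configurations.}
Stage $0$ consists of $D_0$ \emph{roots}, one of which is called $o$. For $1\le s\le L$, stage $s$ consists of $D_s$ \emph{slots}. We number the slots $1,\dots,D$ stage by stage, and write $h(t)=h_s$ for a slot $t$ of stage $s$. The last $D_s/J$ slots of a stage form its \emph{window}. Consider the pentagon with corners
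\[
P_0=P_5=(0,0,0),\quad P_1=(1,0,0),\quad P_2=(1,0,1),\quad P_3=(0,1,1),\quad P_4=(0,1,0),
\]
whose \emph{side} $i\in\{1,\dots,5\}$ runs from $P_{i-1}$ to $P_i$. In a random \emph{configuration} $\omega=(\omega_1,\dots,\omega_D)$, every slot $t$ independently draws three independent items:
\begin{itemize}
\item a pair $(u_t,v_t)$ from Lemma~\ref{lem:rare};
\item a \emph{parent} $a_t$, uniform among all roots and slots of earlier stages;
\item a \emph{position} $(\alpha_t,\beta_t,\gamma_t)$. With probability $1-5\eps$ the slot is \emph{idle}, and its position is $P_1$. For each $i$, with probability $\eps$ it is \emph{moving on side $i$}, and its position is $P_{i-1}+\frac lQ(P_i-P_{i-1})$ for a uniform $l\in\{0,\dots,Q-1\}$.
\end{itemize}
We set $\gamma_o=1$, and $\gamma_a=0$ for the other roots. The expected number of slots in the window of stage $s$ with a given parent and a given side is
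\[
b_s\triangleq\frac{\eps D_s/J}{D_0+\dots+D_{s-1}}\in[J/2,J].
\]

\paragraph{Step 2: Scores.}
Let $A_a=0$ for each root $a$. For each slot define the integer-valued scores
\[
U_t=z(u_t),\qquad W_t=A_{a_t}\cdot z(v_t),\qquad A_t=A_{a_t}+U_t-W_t.
\]
For consistent $z$, the value of $A_t$ is $z(u_t)$ if $z(v_t)=1$, and is that of $A_{a_t}$ otherwise. So all these scores take values in $\{0,1\}$ at consistent assignments. The score of the configuration is
\begin{equation}\label{eq:score}
f_\omega\triangleq\sum_th(t)\big(\alpha_tU_t+\beta'_tW_t\big),\qquad
\beta'_t=\min\big(\{\beta_t\}\cup\{\gamma_a:a\text{ is a proper ancestor of }t\}\big).
\end{equation}
We let $\pi$ be the distribution of $f_\omega$. We also use \eqref{eq:score} when a slot is put elsewhere on the pentagon. If $\gamma_t=0$, then $\beta'$ vanishes on all proper descendants of $t$. This has the following consequence.
\begin{enumerate}[label=$(\ast)$]
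\item If $t$ is at $P_0$, then $f_\omega$ does not depend on $(a_t,u_t,v_t)$. If $t$ is at $P_1$, it does not depend on $(a_t,v_t)$. If $t$ is at $P_4$, it does not depend on $u_t$.
\end{enumerate}

\paragraph{Step 3: Smoothing.}
Let $X_\omega=f_\omega+\eta\sum_t(\xi_tU_t+\xi'_tW_t)$, where the $\xi_t,\xi'_t$ are independent and uniform in $\{0,\dots,R_*-1\}$. The added noise does not depend on the positions. For a moving slot $t$, let $g_t$ be the change in $f_\omega$ when its parameter $l$ increases by one. For an idle slot let $g_t=0$.

Each $g_t/\eta$ is an integer combination of the $U$'s and $W$'s. Its coefficients have absolute sum at most $2Dh_1/h_L\le B$. Hence $\TV(X_\omega,X_\omega+g_t)\le B/R_*=R^{-2D-2}$, and $|g_t(z)|\le B\eta$ for consistent $z$.

\paragraph{Step 4: Edges.}
A \emph{chain} is a sequence of slots, all moving on side $3$, in which the first has parent $o$ and each later one has its predecessor as parent. For $y\in\mathbb R^D$, let $\|y\|_\omega$ be the maximum of the following quantities:
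\begin{enumerate}[label=$(N\arabic*)$]
\item $|y_t|$ for every slot $t$, and $L|y_t|$ for every slot on side $2$ or $4$;
\item $\frac{J}{p\eps D_s}\sum_t|y_t|$ for every stage $s$, summing over its window slots on side $1$;
\item $\frac1{qb_s}\sum_t|y_t|$ for every stage $s$ and every $a$, summing over its window slots on side $5$ with parent $a$;
\item $|\sum_ty_t|$ for every chain, summing over the slots of the chain.
\end{enumerate}
Apply Lemma~\ref{lem:norm} to $X_\omega$ and $g_1,\dots,g_D$, with $j=2D$ and the seminorm $x\mapsto\|(Qx_t/h(t))_t\|_\omega$. Next, a \emph{variant} of $\omega$ is $\omega$ itself or the result of putting one slot at one corner. For each of the at most $6D$ variants $\omega'$, add the random edge $\{f_{\omega'},X_{\omega'}\}$ with weight $D^5$. Call the resulting edge set $\mathcal E_\omega$.

Let $\mathcal E$ be the union of all $\mathcal E_\omega$, each scaled by the probability of $\omega$. The vertices of $G_0$ are the scores that appear in $\mathcal E$. Its edges are those of $\mathcal E$, with loops dropped, parallel edges merged, and all weights multiplied by a power of two $\mu\in[\sqrt{Lp}/92,\sqrt{Lp}/46]$.

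There are $m^{\mathrm{poly}(D)}$ configurations. Each gives $2^{\mathrm{poly}(D)}$ edges between scores of at most $2D$ variables. Every weight is a sum of products of the probabilities and parameters listed above. This gives the bounds on time and numbers in Theorem~\ref{thm:cut}.

\subsection{Analysis of the reduction for \YES\ instances}\label{sec:yes}

\begin{lemma}\label{lem:yes}
For a \YES\ instance, some $S$ has $\pi(S)\in[1/3,2/3]$ and $\cut_{\mathcal E}(\one_S)\le46/\sqrt{Lp}$.
\end{lemma}

\begin{proof}
Take $z$ from Lemma~\ref{lem:rare}. Call $\omega$ \emph{typical} if, for every stage $s$ and every possible parent $a$:
\begin{enumerate}[label=(\roman*)]
\item $a$ has at most $11J^2$ moving children in stage $s$;
\item at most $5p\eps D_s/J$ window slots are on side $1$ and have $z(u_t)=1$;
\item at most $3qb_s$ window slots are on side $5$, have parent $a$, and have $z(v_t)=1$.
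\end{enumerate}
These counts are binomial, with means at most $5J^2$, $2p\eps D_s/J$ and $qb_s$. By \eqref{eq:bin}, $\omega$ is typical except with probability at most $4LD\,2^{-L^2}$.

Call a proper descendant of $a$ \emph{linked} to $a$ if it and all slots between it and $a$ are moving. Suppose $\omega$ is typical and $a$ lies in stage $s$. By (i), at most $(12J^2)^i$ slots of stage $s+i$ are linked to $a$. Hence
\begin{equation}\label{eq:linked}
\sum_{t\text{ linked to }a}h(t)\le h_s\sum_{i\ge1}(12/J)^i\le h_s/L.
\end{equation}

We first bound the length. Put $y_t=Qg_t(z)/h(t)$.
\begin{itemize}
\item On side $1$ we have $y_t=z(u_t)$, and on side $5$ we have $|y_t|\le z(v_t)$.
\item On sides $2$ and $4$, only coefficients of slots linked to $t$ change. So $|y_t|\le1/L$ for typical $\omega$, by \eqref{eq:linked}.
\item On side $3$, $y_t$ is $W_t(z)-U_t(z)$ or $-U_t(z)$. If $t$ lies on a chain, all its ancestors have $\gamma=1$, and so $y_t=A_{a_t}(z)-A_t(z)$. The sum over a chain therefore telescopes to $0$ or $-1$.
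\end{itemize}
Thus $\|y\|_\omega\le5$ for typical $\omega$. We always have $\|y\|_\omega\le LD^2$, so $\E\|y\|_\omega\le6$. A basis vector has seminorm at most $L/\eta$ in our application of Lemma~\ref{lem:norm}, so the error term there is at most $16LD^7/R\le1$. The edges of the variants have total length at most $6D\cdot D^5\cdot2DR_*\eta\le1$. Altogether, $\len_{\mathcal E}(z)\le8$.

Now consider $Z=\sum_th(t)\alpha_tz(u_t)$. Its terms are independent and at most $J^{-6}$. Since $\Var(\alpha_tz(u_t))\ge p/2$, its variance $\sigma^2$ is at least $Lp/2\ge1/J$. Only slots linked to $o$ have $\beta'_t>0$. So \eqref{eq:linked} gives $|f_\omega(z)-Z|\le J^{-3}$ for typical $\omega$. By the Berry--Esseen theorem, the set $S_\tau=\{f:f(z)>\tau\}$ has $\pi(S_\tau)\in[1/3,2/3]$ for every $\tau\in[\E Z,\E Z+\sigma/4]$. Finally, $\int\cut_{\mathcal E}(\one_{S_\tau})\,d\tau=\len_{\mathcal E}(z)\le8$. So some $\tau$ in this interval gives a cut of weight at most $32/\sigma\le46/\sqrt{Lp}$.
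\end{proof}

\subsection{Analysis of the reduction for \NO\ instances}\label{sec:no}

Fix a \NO\ instance and a vertex set $S$, and let $F=\one_S$. Define
\[
\tilde F(\omega)=\E_\xi F(X_\omega),\qquad y_t(\omega)=\frac{Q}{h(t)}\,\partial(X_\omega,g_t),\qquad N(\omega)=1+\cut_{\mathcal E_\omega}(F).
\]
Thus $\E N=1+\cut_{\mathcal E}(F)$, and advancing slot $t$ by one step changes $\tilde F$ by exactly $h(t)y_t/Q$. Steps 3 and 4 give, for every $\omega$ and each of its variants $\omega'$,
\begin{equation}\label{eq:basic}
\|y(\omega)\|_\omega\le N(\omega),\qquad |y_t(\omega)|\le\frac{QB}{h_LR_*}\le D^{13},\qquad |F(f_{\omega'})-\tilde F(\omega')|\le\frac{N(\omega)}{D^5}.
\end{equation}
We will show that $\Var F(f_\omega)=O(\sqrt p)\,\E N$. We reveal the slots one at a time, and charge the variance from each stage to the gain of a greedily built chain.

\subsubsection{Greedy chains and exchangeable slots}

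For each sign $\sigma\in\{+1,-1\}$ we build a chain, starting from $a_0^\sigma=o$. Let $\mathcal G_s$ denote the data of stages $1,\dots,s$. The \emph{gain} of stage $s$ is
\[
\Gamma_s^\sigma\triangleq\max\Big(\{0\}\cup\big\{-\sigma\,\E[y_t\mid\mathcal G_s]:\ t\text{ is in stage }s,\text{ on side }3,\ a_t=a_{s-1}^\sigma\big\}\Big).
\]
If $\Gamma^\sigma_s>0$, we append the first maximising slot to the chain and call it $a_s^\sigma$. Otherwise $a^\sigma_s=a^\sigma_{s-1}$.

\begin{lemma}\label{lem:gain}
For both signs, $\sum_{s=1}^L\E\,\Gamma_s^\sigma\le\E N$.
\end{lemma}

\begin{proof}
The choice made in stage $s$ is determined by $\mathcal G_s$. So the left-hand side is the expectation of $-\sigma\sum_ty_t$, summed over the final chain. Now use $(N4)$ and \eqref{eq:basic}.
\end{proof}

For the next three lemmas, fix a slot $t$ of stage $s$, and fix $\omega_1,\dots,\omega_{t-1}$. All expectations in them are conditional on this history, which determines $a^\sigma_{s-1}$. Let $n_t$ be the number of slots $t'\ge t$ in stage $s$, and put
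\[
\bN=\E N,\qquad \theta_\sigma=\E\,\Gamma_s^\sigma+\bN/L,\qquad \bar y(x)=\E[y_t\mid\omega_t=x].
\]
We have $\bN\ge1$, and $\theta_\sigma\le2\bN$ by $(N1)$.

Suppose we exchange the data of $t$ and of a later slot $t'$ in the same stage, and also exchange all parent pointers to them. This preserves the history, the distribution of $\omega$ and the distribution of $X_\omega$, and it exchanges $y_t$ with $y_{t'}$. Hence
\begin{equation}\label{eq:sym}
\E[y_{t'}\mid\omega_{t'}=x]=\bar y(x)\qquad\text{for all }t'\ge t\text{ in stage }s.
\end{equation}
So if $\bar y$ is large on a rare set of outcomes, some later slot is still likely to fall in that set. The next lemma makes this precise.

\begin{lemma}\label{lem:top}
Let $\mathcal D$ be a set of outcomes of a slot of stage $s$, and let $\Gamma\ge0$ be a random variable. For each $t'\ge t$ in stage $s$, let $Z_{t'}$ be a random variable with $|Z_{t'}|\le D^{13}$ and $\E[Z_{t'}\mid\omega_{t'}=x]=\bar Z(x)$. Suppose $Z_{t'}\le\Gamma$ whenever $\omega_{t'}\in\mathcal D$. Then every $\theta\ge\max\{\E\,\Gamma,1/L\}$ satisfies
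\[
\E\big[(\bar Z(\omega_t)-2\theta)_+\;\big|\;\omega_t\in\mathcal D\big]\le\frac{2L^2\theta}{n_t\Pr[\omega_t\in\mathcal D]}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal D'=\{x\in\mathcal D:\bar Z(x)>2\theta\}$ have probability $\delta$. By \eqref{eq:bin}, at most $2n_t\delta+L^2$ of the $n_t$ slots fall in $\mathcal D'$, except with probability $2^{-L^2}$. Therefore
\[
n_t\,\E[\bar Z\one_{\mathcal D'}]=\E\sum_{t':\,\omega_{t'}\in\mathcal D'}Z_{t'}\le(2n_t\delta+L^2)\theta+D^{14}2^{-L^2}\le(2n_t\delta+2L^2)\theta.
\]
Subtract $2n_t\delta\theta$ and divide by $n_t\Pr[\omega_t\in\mathcal D]$.
\end{proof}

\subsubsection{The effect of one slot}

Let $F_i(a,u,v)$ be the expectation of $F(f_\omega)$ when slot $t$ has parent $a$, pair $(u,v)$ and position $P_i$. By $(\ast)$, $F_0$ is a constant, and the following \emph{responses} are well defined:
\[
\rho(u)=\frac{F_1-F_0}{h_s},\qquad \rho_a(v)=\frac{F_4-F_0}{h_s},\qquad \Delta(x)=\frac{\E[F(f_\omega)\mid\omega_t=x]-F_0}{h_s}.
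\]
If $x$ is idle with pair $(u,v)$, then $\Delta(x)=\rho(u)$.

Let $Y_i(a,u,v)$ and $\hat Y_i(a,u,v)$ be the averages of $\bar y$ and of $|\bar y|$ over the $Q$ positions of side $i$. The other unrevealed slots are independent of $\omega_t$. So, by telescoping, moving $t$ from $P_{i-1}$ to $P_i$ changes the expectation of $\tilde F$ by exactly $h_sY_i$. Put $e(a,u,v)=\E[N\mid a_t=a,u_t=u,v_t=v]/D^4$. The last bound in \eqref{eq:basic} gives
\begin{equation}\label{eq:paths}
|\rho(u)-Y_1|\le2e,\qquad|\rho_a(v)+Y_5|\le2e,\qquad|\rho(u)-\rho_a(v)+Y_2+Y_3+Y_4|\le2e.
\end{equation}
There are at most $D$ possible parents, so $\E_{u,v}\,e(a,u,v)\le\bN/D^3$ for each fixed $a$.

Write $\Delta=\Delta'+\Delta''$, where $\Delta'$ is $\Delta$ clipped to $[-10\bN,10\bN]$.

\begin{lemma}\label{lem:tail}
It holds that $\E|\Delta''|=O\big(L^2\bN/(\eps n_t)\big)$.
\end{lemma}

\begin{proof}
Walk along the pentagon from $P_0$ to the position of $x$, and use \eqref{eq:basic} at both ends. This gives
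\[
|\Delta(x)|\le\sum_{i=1}^5\hat Y_i+2\,\E[N\mid\omega_t=x]/D^4.
\]
Apply Lemma~\ref{lem:top} with $Z_{t'}=\pm y_{t'}$, $\Gamma=N$, $\theta=\bN$, and $\mathcal D$ the outcomes on side $i$. By convexity, $\E(\hat Y_i-2\bN)_+\le4L^2\bN/(\eps n_t)$. Sum over $i$ and use $n_t\le D$.
\end{proof}

The next lemma is the only place where we use that the instance is a \NO\ instance.

\begin{lemma}\label{lem:key}
If $t$ is not in the window, then $\E\,\Delta'^2=O\big(p\bN(\theta_{+1}+\theta_{-1})\big)$.
\end{lemma}

\begin{proof}
No slot of the window has been revealed. Taking expectations in $(N2)$ and $(N3)$ and using \eqref{eq:sym}, we get $\E\hat Y_1\le p\bN$, and $\E_{u,v}\hat Y_5(a,u,v)\le q\bN$ for each $a$. By \eqref{eq:paths},
\begin{equation}\label{eq:calib}
\E|\rho(u)|\le2p\bN,\qquad\E|\rho_a(v)|\le2q\bN\quad\text{for each }a.
\end{equation}

Fix $\sigma$, and let $a=a^\sigma_{s-1}$. For this parent define
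\[
\zeta(u,v)=(|Y_2|-2\bN/L)_++(|Y_4|-2\bN/L)_++(-\sigma Y_3-2\theta_\sigma)_++2e.
\]
We apply Lemma~\ref{lem:top} with $\mathcal D$ the outcomes with parent $a$ on a given side, so that $n_t\Pr[\omega_t\in\mathcal D]\ge b_s\ge J/2$.
\begin{itemize}
\item For sides $2$ and $4$, take $Z_{t'}=\pm y_{t'}$, $\Gamma=N/L$ and $\theta=\bN/L$. This is allowed by $(N1)$.
\item For side $3$, take $Z_{t'}=-\sigma\,\E[y_{t'}\mid\mathcal G_s]$, $\Gamma=\Gamma^\sigma_s$ and $\theta=\theta_\sigma$.
\end{itemize}
By convexity, $\E\,\zeta=O(L^2\bN/J)$. Moreover, \eqref{eq:paths} gives
\begin{equation}\label{eq:order}
\sigma\rho(u)\le|\rho_a(v)|+2\theta_\sigma+4\bN/L+\zeta(u,v).
\end{equation}
In words, a response to $u$ that exceeds the gain of the chain forces a response to $v$.

Let $T=\{v:|\rho_a(v)|>\bN/L\}$. By \eqref{eq:calib}, $\Pr[v\in T]\le2Lq$. Recall that $\theta_\sigma\ge\bN/L$. If $\sigma\rho(u)>8\theta_\sigma$ and $v\notin T$, then \eqref{eq:order} gives $\zeta(u,v)\ge\bN/L$. By Lemma~\ref{lem:rare} and the choice of $J$,
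\[
\Pr[\sigma\rho(u)>8\theta_\sigma]\le\frac pL+\frac{L\,\E\,\zeta}{\chi\bN}=\frac pL+O\Big(\frac{L^3}{\chi J}\Big)\le\frac{2p}L.
\]
Now split the outcomes into the moving ones, the idle ones with $|\rho(u)|>8(\theta_{+1}+\theta_{-1})$, and the remaining idle ones. We obtain
\[
\E\,\Delta'^2\le100\bN^2\Big(5\eps+\frac{4p}L\Big)+8(\theta_{+1}+\theta_{-1})\,\E|\rho(u)|.
\]
The lemma follows from \eqref{eq:calib}, $\eps\le p/L$ and $\theta_\sigma\ge\bN/L$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:cut}}

We now let the history vary. Write $\bN_t$, $\Delta'_t$ and $\Delta''_t$ for the quantities above at slot $t$, and $\E_t$ for expectation given $\omega_1,\dots,\omega_{t-1}$. Put $K=p^{-1/2}$ and $I_t=\one[\bN_t\le K]$, and define
\[
M'=\sum_tI_t\,h(t)(\Delta'_t-\E_t\Delta'_t),\qquad M''=\sum_tI_t\,h(t)(\Delta''_t-\E_t\Delta''_t).
\]
The sequence $(\bN_t)$ is a nonnegative martingale. So, except with probability $\E N/K$, every $I_t$ equals $1$. In that case $F(f_\omega)-\E F(f_\omega)=M'+M''$. Since $F$ is Boolean and $\min\{1,(x+y)^2\}\le2x^2+2|y|$, we have
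\begin{equation}\label{eq:var}
\Var F(f_\omega)\le\sqrt p\;\E N+2\,\E M'^2+2\,\E|M''|.
\end{equation}

The terms of $M'$ are orthogonal, and $\sum_th(t)^2=1$ in every stage. Outside the windows we use Lemma~\ref{lem:key}. The windows hold a $1/J$ fraction of each stage, and there we use $|\Delta'_t|\le10\bN_t$. With $I_t\bN_t\le K$ and Lemma~\ref{lem:gain}, this gives
\[
\E M'^2\le O(pK)\sum_{s=1}^L\Big(\E\,\Gamma_s^{+1}+\E\,\Gamma_s^{-1}+\frac{2\,\E N}L\Big)+\frac{100LK}{J}\,\E N=O(\sqrt p)\,\E N.
\]
By Lemma~\ref{lem:tail},
\[
\E|M''|\le O(L^2/\eps)\sum_{s=1}^Lh_s(1+\ln D_s)\;\E N=O\Big(\frac{L^2\log J}{J^2}\Big)\E N=O(\sqrt p)\,\E N.
\]
Hence \eqref{eq:var} gives $\pi(S)(1-\pi(S))=O(\sqrt p)\,(1+\cut_{\mathcal E}(\one_S))$. Recall that $\cut_{G_0}(S)=\mu\,\cut_{\mathcal E}(\one_S)$ and $\sqrt{Lp}/92\le\mu\le1$. This proves the second item of the theorem. The first follows from Lemma~\ref{lem:yes} and $\mu\le\sqrt{Lp}/46$. \qed

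\subsection{Proof of Lemma~\ref{lem:norm}}\label{sec:norm}

We split each direction $g_i$ along a decision tree. At a leaf all $D$ directions are parallel, so one random edge pays for all of them. A fixed assignment $z$ only pays for the edges on its own root-to-leaf path.

We may assume that there are exactly $j$ variables, by adding unused ones. For two linear expressions in the values of $F$, we write $\Phi\approx\Psi$ \emph{with error $\delta(z)$} if
\[
\Phi-\Psi=\sum_ec_e\big(F(f_e)-F(f'_e)\big)\qquad\text{and}\qquad\sum_e|c_e|\,|f_e(z)-f'_e(z)|\le\delta(z),
\]
where the coefficients and scores do not depend on $F$ or $z$. Errors add up when such relations are combined. If $X'$ and $Y$ are independent random scores, then
\[
\partial(X'+Y,g)-\partial(X',g)=\sum_f\big(\Pr[X'+g=f]-\Pr[X'=f]\big)\,\E[F(f+Y)-F(f)].
\]
Consequently,
\begin{equation}\label{eq:shift}
\partial(X'+Y,g)\approx\partial(X',g)\quad\text{with error }2\,\TV(X',X'+g)\,\E|Y(z)|.
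\end{equation}

For a binary string $a$ of length at most $j$, let $\one_a$ be the score indicating that the first $|a|$ variables spell $a$. Put $R_l=R^{j+2-l}$ and $X_\emptyset=X$. For $|a|=l<j$ define
\[
X_{a0}=X_{a1}=X_a^+=X_a+\sum_{i=1}^D\big(\xi_i\one_{a0}+\xi'_i\one_{a1}\big)g_i,
\]
where the $\xi_i,\xi_i'$ are fresh and uniform in $\{0,\dots,R_{l+1}-1\}$. For $|a|=j$, let $X_a^+=X_a+\xi\eta\one_a$ with $\xi$ fresh and uniform in $\{0,\dots,R-1\}$. Then $\TV(X_a,X_a+\one_ag_i)\le1/R_{|a|}$ for all $a$ and $i$.

Fix $i$, and let $z$ be as in the second item of the lemma. For $|a|<j$, two uses of \eqref{eq:shift} give
\begin{align*}
\partial(X_a,\one_ag_i)&\approx\partial(X_a^+,\one_ag_i)=\partial(X_a^+,\one_{a0}g_i)+\partial(X_a^++\one_{a0}g_i,\one_{a1}g_i)\\
&\approx\partial(X_{a0},\one_{a0}g_i)+\partial(X_{a1},\one_{a1}g_i).
\end{align*}
The two errors are at most $(2DB\eta/R)\one_a(z)$ and $(2B\eta/R)\one_a(z)$.

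For $|a|=j$, we have $\one_ag_i=b\,\eta\one_a$ for the integer $b=g_i(a)/\eta$. The quantity $\partial(X_a^+,b\eta\one_a)$ telescopes into $|b|$ terms $\mathrm{sign}(b)\,\partial(X_a^++l\eta\one_a,\eta\one_a)$ with $|l|\le|b|$. So \eqref{eq:shift} gives
\[
\partial(X_a,\one_ag_i)\approx\partial(X_a^+,b\eta\one_a)\approx b\,\partial(X_a^+,\eta\one_a).
\]
The errors are at most $(2\eta/R)\one_a(z)$ and $(2B^2\eta/R)\one_a(z)$, because $|b|\le B$ when $\one_a(z)=1$.

Exactly one string of each length has $\one_a(z)=1$. Summing over the tree, we get
\begin{equation}\label{eq:decomp}
\partial(X,g_i)\approx\sum_{|a|=j}\frac{g_i(a)}\eta\,\partial(X_a^+,\eta\one_a)\quad\text{with error }\frac{8jDB^2\eta}R.
\end{equation}
For every leaf $a$, put into $\mathcal E$ the random edge $\{X_a^+,X_a^++\eta\one_a\}$ with weight $\|(g_i(a))_i\|/\eta$. For every $i$, put into $\mathcal E$ the pairs $\{f_e,f_e'\}$ that witness \eqref{eq:decomp}, with weights $|c_e|\,\|e_i\|$. The first item follows from \eqref{eq:decomp} and the triangle inequality. For the second, only the leaf that agrees with $z$ gives an edge of nonzero length, and it contributes $\|(g_i(z))_i\|$. The bound on the number of edges follows by enumerating the noise. \qed

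\section{Hierarchical clustering for well-clustered graphs}\label{sec:hc}

A cheap tree needs cheap cuts at every level, whereas Theorem~\ref{thm:cut} gives only one. We obtain the others from a Cartesian product, and then replace each vertex by a cluster.

\subsection{From balanced cuts to trees}

\begin{lemma}\label{lem:tree}
In time $m^{L^{O(L)}}$, an instance of a fixed \Dense\ problem can be mapped to an integer $k\ge L$ and an $n$-vertex graph $G$ such that:
\begin{enumerate}
\item $n\le2k^{16}$, $\lambda_k\le k^{-13}$, $\lambda_{k+1}\ge1/2$, and $w_{\max}/w_{\min}\le\mathrm{poly}(n)$;
\item for a \YES\ instance, $\OPT_G=O(n)$;
\item for a \NO\ instance, $\cut_G(S)=\Omega(\sqrt L)$ whenever $n/3\le|S|\le2n/3$, and so $\OPT_G=\Omega(\sqrt L\,n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $G_0$ and $\pi$ from Theorem~\ref{thm:cut}, and let $G_0$ have vertex set $V_0$ and total weight $W$. Let $d=\lceil\log_{3/2}L\rceil$. Let $\ell$ be the least integer for which $2^\ell$ exceeds both $dW$ and the $d$-th power of the common denominator. Give $V_0^d\times\{0,1\}^\ell$ the product measure $\Pi$, which is $\pi$ on each copy of $V_0$ and uniform on each bit.

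Define a graph $H$ on this set by joining points that differ in one coordinate. The weight of such an edge is the product measure of the other coordinates, multiplied by the weight in $G_0$ for a coordinate in $V_0$, and by $L$ for a bit. Edges of weight zero are omitted. Let $k=|V(H)|\ge L2^\ell$. The total weight of $H$ is $dW+\ell L\le k$, and each edge has weight at least $k^{-2}$.

Put $M=k^{16}$. To obtain $G$, attach to every $x\in V(H)$ one \emph{heavy} pendant vertex by an edge of weight $k^{14}$, and $\lceil M\,\Pi(x)\rceil$ \emph{light} pendant vertices by edges of weight $L/M$. This gives $k$ stars, and $M\le n\le M+3k$. The bounds on time and weights are immediate.

\emph{Spectrum.} Each star has volume at least $2k^{14}$ and cut at most $k$, so $\lambda_k\le k^{-13}$ by \eqref{eq:cheeger}. Let $d^*_x$ be the degree of $x$ inside its star; it is at least half of its degree in $G$. The nonzero normalised Laplacian eigenvalues of a weighted star are $1$ and $2$. So if $\sum_xd^*_x\phi(x)=0$ on each star, then
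\[
\sum_{\{x,y\}\in E}w_{xy}(\phi(x)-\phi(y))^2\ge\sum_xd^*_x\phi(x)^2.
\]
These are $k$ linear conditions on $\phi$, and the Courant--Fischer theorem gives $\lambda_{k+1}\ge1/2$.

\emph{\YES\ instances.} Let $S_0$ be the cut from Theorem~\ref{thm:cut}. Split $V(H)$ by membership in $S_0$ of the coordinates $1,\dots,d$ in turn, then by the $\ell$ bits in turn, and then arbitrarily.
\begin{itemize}
\item At depth $i<d$, nodes have mass at most $(2/3)^i$, and the total weight cut is at most $1$.
\item At depth $d+i$ with $i<\ell$, nodes have mass at most $2^{-i}/L$, and the total weight cut is $L$.
\item The remaining weight is at most $dW$, and it is cut in nodes of mass at most $2^{-\ell}$.
\end{itemize}
Thus $\sum w_{xy}\Pi(x\vee y)\le3+2+1$ over the edges of $H$. Replace every leaf by a tree on its star, in which the centre and the heavy vertex are siblings. A node of mass $\delta$ now has at most $M\delta+3k$ vertices. The edges of $H$ cost at most $6M+3k^2$, and the heavy edges cost $2k^{15}$. The light edges have total weight at most $2L$ and lie in stars of size at most $M/L+3$. The total cost is $O(M)$.

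\emph{\NO\ instances.} Apply Theorem~\ref{thm:cut} in each of the first $d$ coordinates with the others fixed, and use the weight $L$ in each bit. The Efron--Stein inequality then gives, for every $S'\subseteq V(H)$,
\[
\cut_H(S')\ge c\sqrt L\;\Pi(S')(1-\Pi(S'))-d.
\]
Let $n/3\le|S|\le2n/3$, and let $S'$ be the set of centres in $S$. If $S$ cuts more than $M/10$ light edges, then $\cut_G(S)\ge L/10$. Otherwise $\big||S|-M\,\Pi(S')\big|\le M/10+3k$, and so $\Pi(S')\in[1/5,4/5]$. As $d=O(\log L)$, we get $\cut_G(S)\ge\cut_H(S')=\Omega(\sqrt L)$. The bound on $\OPT_G$ follows from \eqref{eq:balanced}.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $\alpha(n)=o\big(\sqrt{\log\log n/\log\log\log n}\big)$. Suppose that a deterministic polynomial-time algorithm returns an $\alpha(n)$-approximate \HC\ tree whenever it is given $G$ and $k$ as in the first item of Lemma~\ref{lem:tree}. Then every \Dense\ problem can be solved in time $m^{O(\log m)}$. Consequently:
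\begin{enumerate}
\item $\mathsf{NP}\subseteq\bigcap_{\eps>0}\mathsf{BPTIME}(2^{s^\eps})$, where $s$ is the input length;
\item granting Lemma~\ref{lem:oai}, also $\mathsf{NP}\subseteq\mathsf{DTIME}(s^{O(\log s)})$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a \Dense\ problem, and let $L=\lfloor c'\log\log m/\log\log\log m\rfloor$. Choose the constant $c'>0$ so that the exponent $L^{O(L)}$ in Lemma~\ref{lem:tree} is at most $\log m$. Then $L\le n\le m^{\log m}$, and so $\alpha(n)=o(\sqrt L)$ as $m\to\infty$. The returned tree has cost $o(\sqrt L\,n)$ for a \YES\ instance and $\Omega(\sqrt L\,n)$ for a \NO\ instance. This decides all large instances in time $m^{O(\log m)}$.

With Lemma~\ref{lem:khot}, we solve \textsf{SAT} in randomised time $2^{O(s^{2\eps})}$ for every $\eps>0$. The second conclusion follows from the reduction after Lemma~\ref{lem:oai}.
\end{proof}

\begin{corollary}\label{cor:others}
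The same conclusions follow from a polynomial-time $\alpha(n)$-approximation for uniform sparsest cut, minimum bisection or minimum linear arrangement in weighted graphs.
\end{corollary}

\begin{proof}
We may take $\alpha$ to be nondecreasing. An $\alpha$-approximation for uniform sparsest cut gives an $O(\alpha)$-approximate \HC\ tree~\cite{CC17,CKMM19}.

Bisecting a graph padded with $n-2i$ isolated vertices approximates the lightest cut with at least $i$ vertices on each side. Trying all $i\le n/2$ approximates uniform sparsest cut within $2\alpha(2n)$.

For linear arrangement we use Lemma~\ref{lem:tree} directly. The leaf order of a tree costs at most as much as the tree, which gives $O(n)$ for a \YES\ instance. The cost of any order is the sum of its prefix cuts, which is $\Omega(\sqrt L\,n)$ for a \NO\ instance.
\end{proof}

\subsection{\texttt{Average Linkage} on graphs of high conductance}

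Our hard instances have many clusters, so they do not settle the question of~\cite{MS21} about \texttt{Average Linkage} for bounded $k$. This algorithm starts from singletons and repeatedly merges the two clusters $A,A'$ that maximise $w(A,A')/(|A||A'|)$, where $w(A,A')$ is the weight between them.

\begin{theorem}\label{thm:AL}
For every large $K$, there is a graph with $n=K^2$ vertices and conductance at least $1/6$ on which \texttt{\upshape Average Linkage} returns a tree of cost $\Omega(\sqrt n)\cdot\OPT_G$, however ties are broken.
\end{theorem}

\begin{proof}
Take a clique of $K$ centres with unit weights. Attach to each centre $K-1$ pendant vertices, the $j$-th by an edge of weight $2/j$. For large $K$, the pendant edges at one centre weigh at most $K$ in total.

Consider a cut and a side of it with $i\le K/2$ centres. Let $x$ be the total degree of the pendant vertices on this side whose centres are on the other side. This side has volume at most $3Ki+x$, and the cut has weight at least $iK/2+x$. So the conductance is at least $1/6$.

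We claim that the algorithm completes every star before it joins two centres. Suppose that each centre has so far absorbed an initial segment of its own pendant vertices, and that the smallest such cluster has size $j<K$. That cluster has similarity $2/j^2$ to its next pendant vertex, whereas any two centre clusters have similarity at most $1/j^2$. So the next merge adds to some centre its heaviest remaining pendant vertex, and the claim follows by induction.

Every binary tree on the unit clique costs $(K^3-K)/3$~\cite{Das16}. Each star has $K$ vertices, so the algorithm pays at least $K(K^3-K)/3$. For comparison, merge the clique first, and then add the pendant vertices one at a time in increasing order of $j$. This tree costs at most $K^3/3+\sum_{j<K}K\cdot\frac2j\cdot K(j+1)\le5K^3$.
\end{proof}

\section{Conclusion}\label{sec:conc}

Unless \textsf{NP} has randomised subexponential-time algorithms, the polynomial-time approximation ratio for Dasgupta's cost must grow with the number of vertices, and on well-clustered graphs with the number of clusters. Our lower bound is still exponentially smaller than the upper bound $O(\sqrt{\log n})$. The second logarithm arises because a gap of $\sqrt L$ uses $L$ stages of geometrically increasing size, and a vertex records all their slots. It is open whether $(\log n)^{\Omega(1)}$ is hard. It is also open whether an explicit growing factor follows from $\mathsf P\ne\mathsf{NP}$ alone, since our reduction is polynomial only for constant $L$.

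\end{document}
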